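\documentclass{article}
\usepackage{amsmath,amssymb,theorem,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{probl}[thm]{Problem}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}}
\newcommand{\proof}{\par\noindent{\sl Proof: \/}}
\newcommand{\proofend}{~\rule{2mm}{3mm}\medskip\par}
\newcommand{\step}[1]{\medskip\par\noindent{\bf Step #1. }}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}

\begin{document}
\title{On the Decomposition of a Single Cell.\\ ``Few Cells, Few Pieces''}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In every dimension $d\ge2$, a cell of an arrangement of $n$ semialgebraic
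surfaces in $\R^d$ can be cut into $O(n^{d-1+\eps})$ sets of bounded
complexity. The exponent $d-1$ is best possible; the bound was known for
$d\le3$. More generally, if a union of cells meets $O(m^\alpha)$ cells of every
subarrangement of $m$ surfaces, where $\alpha\ge d-1$, then
$O(n^{\alpha+\eps})$ sets suffice.
\end{abstract}

\section{Introduction}

\subsection{History: cutting cells into simple parts}

Geometric divide and conquer needs regions which can be described by boundedly
many polynomial inequalities. The cells of an arrangement are usually not like
that, so they have to be cut further. Chazelle, Edelsbrunner, Guibas and Sharir
\cite{CEGS} cut an arrangement of $n$ surfaces in $\R^d$ ($d\ge3$) into
$O(n^{2d-3+\eps})$ simple parts, and Koltun \cite{Kol} lowered the exponent to
$2d-4+\eps$ for $d\ge4$. Of course, $n^d$ is a natural barrier here.

Often only a small portion of the arrangement matters: the positions a robot
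can reach, the space left free by some obstacles, or the region below an
envelope. For such portions one hopes to get below $n^d$.

\subsection{A question on portions of an arrangement.}

A semialgebraic set has \emph{complexity\/} $\le b$ if it is given by a Boolean
formula in the signs of $b$ polynomials of degree $\le b$. A \emph{surface\/}
is a closed semialgebraic subset of $\R^d$ of dimension $\le d-1$. Thus patches
are allowed, and no general position is assumed. The \emph{cells\/} of a finite
family $H$ of surfaces are the connected components of
$\R^d\setminus\bigcup H$. Throughout, $d\ge2$ and $b$ are fixed, and the members
of $H$ have complexity $\le b$.

\begin{probl}\label{TheProbl}
If a portion of an arrangement is much simpler than the whole, can it be cut
into correspondingly few sets of bounded complexity? In particular, are about
$n^{d-1}$ sets enough for one cell?
\end{probl}
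Agarwal, Ezra and Sharir \cite{AES} discuss this question, for vertical
decompositions, as a fundamental one which had stayed largely open for $d\ge3$.
We shall measure simplicity just by counting cells.
\begin{defn}
A set $P\subset\R^d\setminus\bigcup H$ is \emph{$\alpha$--sparse, up to a factor
$A$,\/} if it meets at most $A|H'|^\alpha$ cells of $H'$, for every non-empty
$H'\subset H$.
\end{defn}

\subsection{More history: old results in $\R^3$ and $\R^4$.}

In general position, the boundary of a single cell has $O(n^{d-1+\eps})$ faces.
This is due to Sharir \cite{Sha} for envelopes, to Halperin and Sharir
\cite{HS} for $d=3$, and to Basu \cite{Bas} in general. A bound on the number of
faces does not provide a decomposition, though. Beyond the plane, the main
results on the latter are the following.
\begin{prop}\label{OldProp}
The vertical decomposition has size
\begin{enumerate}[(i)]
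\item $O(n^{2+\eps})$ for a single cell in $\R^3$;
\item $O\bigl(n^\eps(n^2+U(n))\bigr)$ for the complement of the union of $n$
sets in $\R^3$, where $U(m)$ bounds the number of faces of the union of at most
$m$ of them;
\item $O(n^{3+\eps})$ for the region below a lower envelope in $\R^4$.
\end{enumerate}
\end{prop}
\proof See \cite{SS} for (i), and \cite{AES,AES2} for (ii) and (iii).
\medskip\par
For a general single cell in dimension $d\ge4$ we know of no earlier bound
$o(n^d)$.

\section{The main result and some consequences.}

\subsection{Sparse sets.}

\begin{thm}[Main Theorem]\label{MainThm}
Let $d-1\le\alpha\le d$ and $\eps>0$. If $P$ is $\alpha$--sparse, up to a factor
$A$, for a family $H$ of $n$ surfaces, then $P$ can be covered by at most
$$C^*\cdot n^{\alpha+\eps}$$
pairwise disjoint semialgebraic sets of complexity $\le C^*$. Each of them meets
$P$, avoids every surface of $H$, and is homeomorphic to an open ball of some
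dimension. Here $C^*=C^*(d,b,\alpha,A,\eps)$.
\end{thm}
If $P$ is a union of cells, these sets form a partition of $P$, which we call a
\emph{decomposition}. It is not the vertical decomposition, and the complexity
of its members depends on $\eps$. The content of the Theorem lies in the range
$\alpha<d$; the case of a whole arrangement only serves as a tool
(Corollary~\ref{ZoneCor}).

\subsection{Cells, zones and free space.}

\begin{cor}\label{CellCor}
A single cell has a decomposition of size $O(n^{d-1+\eps})$. So does the union
of all cells met by one further surface of bounded complexity.
\end{cor}
This includes the region below a lower envelope. The exponent cannot be
lowered, see Example~\ref{LowerExa}.

\begin{cor}\label{UnionCor}
Consider $n$ closed sets of bounded complexity in $\R^d$. If the complement of
the union of any $m$ of them has $O(m^\alpha)$ connected components, then the
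complement of the union of all has a decomposition of size
$O\bigl(n^\eps(n^{d-1}+n^\alpha)\bigr)$.
\end{cor}
Unlike in Proposition~\ref{OldProp}(ii), only components are counted, not faces.

\begin{cor}\label{CuttingCor}
In Theorem~\ref{MainThm}, for $2\le r\le n$, the set $P$ can be covered by
$O(r^{\alpha+\eps})$ disjoint sets of bounded complexity, each met by at most
$n/r$ surfaces.
\end{cor}
We leave the following unanswered.
\begin{probl}
Can $n^\eps$ be replaced by a power of $\log n$? Can the decomposition be
computed in time close to its size?
\end{probl}

\subsection{Where the ideas come from.}

The plan is adapted from Elekes \cite{Ele}, who bounded the number of affine
maps that carry a large part of a planar point set into itself. He assumes that
the set is ``proper $2$--dimensional'', i.e., that it occupies a positive
proportion of the cells of an arrangement. Then most of its points have tame
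neighborhoods. After some pruning he records every map by a small triangle, and
he counts the small triangles neighborhood by neighborhood.

We record the sets of a decomposition by bounded tuples of nearby surfaces and
count these tuples in the same manner. Proper dimension is not given to us, so
we have to produce it: if there are too many sets, then those along a typical
surface occupy all boxes of a $(d-1)$--dimensional grid. In most boxes the
surface behaves like a flat wall, and walls create many cells.

Several tools are borrowed as well. Bases of maximal volume go back to
Auerbach. Treating polynomials as vectors is the usual linearization, see
\cite{AM}. Our trees are hierarchical cuttings in the spirit of Chazelle
\cite{Cha}. Proposition~\ref{NormalProp} is a variant of normal forms of Bukh,
Loh and Nivasch \cite{BLN} and of P\'or \cite{Por}. The recursion in
Lemma~\ref{GridLem} follows that of Marcus and Tardos \cite{MT}.

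\section{Fine points and an example}

\subsection{Proof of the Corollaries}

A cell of $H$ lies in one cell of any subfamily. A surface of bounded complexity
meets $O(m^{d-1})$ cells of $m$ surfaces, by (R2) below. This gives
Corollary~\ref{CellCor}. For Corollary~\ref{UnionCor}, let $H$ consist of the
boundaries and let $P$ be the complement of the union. A cell of $m$ boundaries
which meets $P$ is a component of the complement of the corresponding $m$ sets.
For Corollary~\ref{CuttingCor}, apply the Theorem to a $(1/r)$--net
$H'\subset H$ of size $O(r\log r)$, the ranges being the families of surfaces
that meet a set of complexity $\le C^*$.

\subsection{An example in $\R^d$}

\begin{exa}\label{LowerExa}
The $(d-1)m$ half-hyperplanes $\{x_k=j,\ x_d\le0\}$, where $1\le k<d$ and
$1\le j\le m$, have a single cell. Its section by $x_d=-1$ has $(m+1)^{d-1}$
components. A subset of the cell of bounded complexity meets $O(1)$ of these.
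Hence $\Omega(n^{d-1})$ sets are necessary.
\end{exa}

\section{Some Lemmata and the main proof}

We use three standard facts.
\begin{enumerate}[(R1)]
\item Boolean operations, projections, closures, connected components,
triangulations and $C^1$ cylindrical decompositions turn sets of bounded
complexity into boundedly many such sets, uniformly in the coefficients.
Moreover (Hardt's theorem), let $F:U\to\R^k$ be continuous and
$a_1,\dots,a_m\subset U$, all of bounded complexity, with $m$ bounded. Then
$\R^k$ splits into $O(1)$ sets $X$ of bounded complexity such that $F^{-1}(X)$
is homeomorphic, over $X$, to the product of $X$ and a fiber, each $a_j$
corresponding to a product. See \cite{BCR,vdD}.
\item The sign conditions of $m$ polynomials of bounded degree have $O(m^k)$
connected components on a $k$--dimensional set of bounded complexity
\cite{BPR}. In particular, a set of dimension $<k$ and of bounded complexity
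meets $O(N^{k-1})$ closed boxes of an $N\times\dots\times N$ grid in $\R^k$.
Also, a fixed first order formula with real parameters selects only $n^{O(1)}$
subsets (``ranges'') from $n$ polynomials or surfaces, so the $\eps$--net
theorem \cite{HW} applies.
\item A directed graph with out-degrees $\le D$ and at least $m(2D+1)$ vertices
has $m$ independent vertices.
\end{enumerate}

\subsection{Close points}

Let $R$ be a finite list of polynomials of degree $\le b$. They live in a vector
space of dimension $L=\binom{b+d}{d}$. Two points $p,q$ are
\emph{$C$--close for $R$\/} if the same members of $R$ vanish at $p$ and at $q$,
and the \emph{ratios\/} $|h(p)/h(q)|$ of the other members can be covered by $C$
intervals of the form $[x,2x]$. This relation is symmetric and passes to
sublists. If $p,q$ are $C$--close and $q,q'$ are $C'$--close, then $p,q'$ are
$2CC'$--close. A set is \emph{$C$--small\/} if any two of its points are
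$C$--close.

A set is \emph{steady\/} if each member of $R$ has constant sign on it, and
there are at most $L$ non-vanishing \emph{references\/} $y\in R$ such that, for
each non-vanishing $h\in R$, one of the functions $|h/y|$ varies on the set by a
factor $\le2L$. Steady sets are $C_0$--small, for a constant $C_0=C_0(L)$.

\begin{lem}[Compression Lemma]\label{CompressLem}
For every $C$ there is a $C'$ as follows. Given $R$ and a point $p$, there is an
$R'\subset R$ with $|R'|\le C'$ such that the set $U$ of points $C$--close to
$p$ for $R'$ satisfies
\begin{enumerate}[(i)]
\item every point of $U$ is $C'$--close to $p$ for $R$;
\item $U$ is the union of at most $C'$ sets of complexity $\le C'$, steady for
$R$.
\end{enumerate}
\end{lem}
\proof
First put into $R'$ a maximal independent subset of the members vanishing at
$p$. Then all those members vanish on $U$. Scale the others so that $h(p)=1$.

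In any non-empty set $Q$ of them, choose a basis of their span which has maximal
volume. By Cramer's rule, all coefficients of the members of $Q$ lie in
$[-1,1]$. Split $Q$ into $O(1)$ clusters, within which corresponding
coefficients differ by $\le1/(100L)$, and pick a representative from each.

Given a point $q$, let $\mu$ be the largest absolute value of a basis element at
$q$. Each $h\in Q$ and its representative $g$ satisfy $|h(q)-g(q)|\le\mu/100$.
Remove the clusters with $|g(q)|\ge\mu/10$. For the removed members,
\begin{equation}\label{TenEq}
|h(q)-g(q)|\le|g(q)|/10,
\end{equation}
while the remaining ones have $|h(q)|\le0.11\mu$. Start from all the scaled
members and repeat this with whatever remains. As $q$ varies, only $O_C(1)$ sets
$Q$ can occur in the first $C+1$ rounds. Put all their bases and representatives
into $R'$.

For $q\in U$, the successive values of $\mu$ are ratios of members of $R'$, and
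each is less than half of the previous one. So nothing remains after $C$ rounds,
and (\ref{TenEq}) gives (i).

For (ii), classify the points $q\in U$ by the course of the procedure, by the
signs of $R'$, and by two more data. The first is a basis $\{y/y(q)\}$ of
maximal volume among the $g/g(q)$, where $g\in R'$ and $g(q)\ne0$. If
$g=\sum c_yy$, then the numbers $c_yy(q)/g(q)$ lie in $[-1,1]$ and add up to
$1$. The second is a choice, for each $g$, of a $y$ for which this number is
$\ge1/L$. Within a class, $|g/y|$ varies by a factor $\le L$. By (\ref{TenEq}),
the class is steady.\proofend

\begin{lem}\label{PartitionLem}
There is a partition $\Xi(R)$ of $\R^d$ into polynomially many (in $|R|$)
connected steady sets of bounded complexity, called \emph{pieces}, such that
every $C$--small set meets $O_C(1)$ pieces.
\end{lem}
\proof
The signs and the last two data of the previous proof, taken for all of $R$,
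split $\R^d$ into polynomially many steady sets, by (R2). Hence a maximal set
$Z$ of points, no two of which are $C_0$--close, has polynomial size. For each
$p\in Z$ take the steady sets of Lemma~\ref{CompressLem}, with $C=C_0$. These
cover $\R^d$.

By (ii), for any $C$, only $O_C(1)$ points of $Z$ are $C$--close to a given
point. By (i), it follows that a $C$--small set meets $O_C(1)$ sets of the
cover. In particular, each of them meets $O(1)$ others. Order them, subtract
from each the earlier ones, and take connected components.\proofend

\subsection{The ruler lemma}

\begin{prop}\label{NormalProp}
Given $K$, any sufficiently long list of vectors in a space of fixed dimension
contains, in some order, $u_0,\dots,u_K$ of the form $u_j=\sum_l c_{jl}e_l$.
Here the $e_l$ are independent, all $c_{jl}$ are positive, and for $l<l'$ the
quotient $c_{jl'}/c_{jl}$ at least doubles when $j$ grows by one.
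\end{prop}
\proof
We use induction on the dimension $k$; for $k=0$ the sums are empty. If no
proper subspace contains many of the vectors, we can greedily select many of
them, any $k$ of which are independent. By Ramsey's theorem and a choice of
orientation, we may assume that all increasing $k$--tuples have positive
determinant.

Let $1\le l<k$. In an increasing $(k+2)$--tuple, denote the entries at positions
$l,\dots,l+3$ by $y,u,v,z$. Write $[\cdot,\cdot]$ for the determinant with the
other $k-2$ entries held in place, and put
$$\chi(y,u,v,z)=\frac{[y,v]\,[u,z]}{[y,u]\,[v,z]}.$$
By Ramsey's theorem again, for each $l$ we have either $\chi\ge2$ always or
$\chi<2$ always. The latter is impossible. Indeed, modulo the fixed entries,
five increasing vectors can be written, after scaling, as
$(1,x_1),\dots,(1,x_4),(0,1)$ with $x_1<\dots<x_4$. The last four give
$\chi=(x_4-x_2)/(x_3-x_2)$, and the first four give $\chi>(x_4-x_2)/(x_4-x_3)$.
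One of these is $\ge2$.

Now set aside the first $k$ and the last $k$ vectors. Let $c_l(v)$ be the
determinant of the first $l-1$ vectors, $v$, and the last $k-l$ vectors. The
functionals $c_l$ are triangular on the first $k$ vectors, so they have a dual
basis $e_l$. They are positive on the vectors not set aside. From such a $u$ to
a later $v$, the quotient $c_{l+1}/c_l$ is multiplied by a value of
$\chi$.\proofend

A \emph{ruler of length $N$\/} is a function $G=(e/e')^2$, where $e,e'$ are
polynomials of degree $\le b$, together with intervals $Y_i=(y_{i-1},y_i)$,
$1\le i\le N$, such that $y_0>0$ and $y_i\ge2y_{i-1}$. We can shorten a ruler by
keeping some of its intervals and enlarging them until they are adjacent.

It will be convenient to allow vectors $v$ in place of polynomials, and linear
functionals $\phi$ in place of points. Closeness and rulers are then defined
through the values $\phi(v)$.

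\begin{lem}[Ruler Lemma]\label{RulerLem}
Let $k,C,N$ be given. In any sufficiently long list of vectors of $\R^k$ there
are members $v_1,\dots,v_N$, further members $v_1^+,\dots,v_N^+$, and at most
$k^2$ rulers of length $N$, such that for each functional $\phi$ and each $i$
one of the following holds.
\begin{enumerate}[(a)]
\item One of the rulers maps all functionals $C$--close to $\phi$ into its
$i$--th interval.
\item $\phi(v_i)$ and $\phi(v_i^+)$ have the same sign. Moreover, let $\psi$ be
$C$--close to $\phi$ for the list without $v_i$. Then either
$\phi(v_i)=\psi(v_i)=0$, or $|\phi(v_i)/\psi(v_i)|$ is within a factor $9$ of
the ratio of another member.
\end{enumerate}
\end{lem}
\proof
Take $u_0,\dots,u_{2wN}$ from Proposition~\ref{NormalProp}, where $w=w(k,C)$ is
large. Let $v_i=u_{(2i-1)w}$ and let $v_i^+$ be the next vector. For $l<l'$
define a ruler by $(\phi(e_l)/\phi(e_{l'}))^2$ and
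$y_i=(c_{2iw,l'}/c_{2iw,l})^2$.

Suppose that some $\phi(e_l)\ne0$. Say that $l$ \emph{leads\/} at $j$ if
$|c_{jl}\phi(e_l)|\ge2k|c_{jl'}\phi(e_{l'})|$ for all $l'\ne l$. Then
$\phi(u_j)/(c_{jl}\phi(e_l))\in[1/2,3/2]$. Because of the doubling, each $l$
leads on an interval of indices, these intervals follow the order of the $l$,
and they miss only $O_k(1)$ indices.

Let $\psi$ be $C$--close to $\phi$, with possibly one vector omitted. Then
$\psi$ has the same leader as $\phi$ at all but $O_{k,C}(1)$ indices. Indeed,
along the indices with two given different leaders, $|\phi(u_j)/\psi(u_j)|$ is
within a factor $3$ of a sequence which at least doubles at every step, or at
least halves at every step. So it visits any interval $[x,2x]$ only $O(1)$
times.

Let $l$ and $l'$ be the most frequent leaders of $\phi$ among the $w-1$ indices
before and after that of $v_i$, respectively. As $w$ is large, each $\psi$ as
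above shares the leader $l$ with $\phi$ at one of the former indices, and $l'$
at one of the latter. If $l<l'$, this gives (a). If $l=l'$, then $l$ also leads
at $v_i$ and $v_i^+$, for both functionals, whence (b).

Finally, if all $\phi(e_l)$ vanish, then so do all $\psi(e_l)$, since otherwise
$\psi(u_j)\ne0$ for most $j$. Thus (b) holds.\proofend

\subsection{The grid selection lemma}

A \emph{$k$--dimensional $N$--grid\/} consists of $k$ rulers of length $N$. They
define a rational map $F=(F_1,\dots,F_k)$ and $N^k$ open \emph{boxes\/} in
$\R^k$. A set \emph{lies over\/} a box if $F$ maps it into that box. A family of
sets \emph{fills\/} the grid if over each box there lies a member of the family.
(For $k=0$ this means that the family is non-empty.) This is our substitute for
being proper $k$--dimensional.

\begin{lem}[Grid--selection Lemma]\label{GridLem}
Fix $k,N,C$ and $\eps>0$, and let $|R|\le n$. If a family of non-empty
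$C$--small sets fills no $k$--dimensional $N$--grid, then its union meets
$O(n^{k-1+\eps})$ pieces of $\Xi(R)$.
\end{lem}
\proof
The case $k=0$ is trivial. We pass from $k$ to $k+1$. Let $f(n)$ be the largest
number of pieces met by a family that fills no $(k+1)$--dimensional $N$--grid.
Keep one member for each piece met, and choose a point in each member kept. This
gives a set $Z$ of $n^{O(1)}$ points. Let $r$ be a large constant.

\step1
Choose $R_0\subset R$ of size $\le r$ by the $\eps$--net theorem. Then for each
$\sigma\in\Xi(R_0)$, all but $O(n\log r/r)$ members of $R$ satisfy the condition
of steadiness on $\sigma$, with the references of $\sigma$.

Add a random sample to $R_0$, to get a set $S$ of size $O(\sqrt n)$. Let
$p,q\in Z$ be $C_0$--close for $S$. Call $h\in R$ \emph{usual\/} for this pair
if it vanishes at both points, or if its ratio is within a factor $2$ of that of
a member of $S$. Call it \emph{exceptional\/} if this fails even with $18L$ in
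place of $2$.

A polynomial which is not usual either vanishes at exactly one of the points, or
has its ratio in one of $\le C_0+1$ intervals. None of these $\le C_0+2$ classes
meets $S$. As there are polynomially many possible classes, we can choose $S$ so
that, for each pair, all but $O(\sqrt n\log n)$ polynomials are usual.

Let $R_\sigma$ consist of the polynomials exceptional for some such pair in
$Z\cap\sigma$, and put $n_\sigma=|R_\sigma\cup S|$. By the choice of $R_0$,
\begin{equation}\label{MaxEq}
n_\sigma=O(n\log r/r).
\end{equation}
Two points of $Z\cap\sigma$ in one piece of $\Xi(R_\sigma\cup S)$ are
$O(1)$--close for $R$. So the members belonging to these points together meet
$O(1)$ pieces of $\Xi(R)$. Hence
\begin{equation}\label{RecEq}
f(n)\le c\sum_{\sigma\in\Xi(R_0)}f(n_\sigma),
\end{equation}
with $c$ independent of $r$.

\step2
We claim that, with an implied constant independent of $r$,
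\begin{equation}\label{SumEq}
\sum_\sigma n_\sigma=O(nr^{k-1+\eps})+o(n),
\end{equation}
where the first term is absent if $k=0$.

Let $\sigma^+$ be the union of the members whose chosen point is in $\sigma$.
This set is $O(1)$--small for $R_0$. Let $N_1$ be large in terms of $N,k,L$.
Suppose that $h\in R_\sigma$ for more than a suitable multiple of $r^{k-1+\eps}$
pieces $\sigma$ (for at least one, if $k=0$). By induction, the corresponding
$\sigma^+$ fill a $k$--dimensional $N_1$--grid. There are $O_r(1)$ possible
tuples of $N_1^k$ pieces. So it suffices to show that fewer than $n^{2/3}$
polynomials $h$ can share a tuple, and hence a grid.

Assume otherwise. For each such $h$ and each box, fix a pair in the respective
piece for which $h$ is exceptional. By (R3) there is a long list of these
polynomials, each of them usual for all the pairs of all the others. Apply
Lemma~\ref{RulerLem} to this list, with $\max(C,3C_0)$ and $N_1$, to get
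$h_1,\dots,h_{N_1}$.

Let $p,q$ be the pair fixed for $h_i$ and a box. It is $3C_0$--close for the
rest of the list, and $h_i$ is exceptional, so (b) fails for evaluation at $p$.
Therefore one of $\le L^2$ rulers maps the whole member belonging to $p$ into
its $i$--th interval. Color the pairs (box, $i$) by this ruler. The product
Ramsey theorem gives a filled $(k+1)$--dimensional $N$--grid, a contradiction.

\step3
If $k=0$, then $f(n)\le O_r(1)f(o(n))$, whence $f(n)=O(n^\eps)$. Otherwise put
$\gamma=k+2\eps$. By (\ref{MaxEq}) and (\ref{SumEq}), for large $n$,
$$\sum n_\sigma^\gamma=O(r^{-\eps}\log^\gamma r)\cdot n^\gamma .$$
For $r$ large, (\ref{RecEq}) yields $f(n)=O(n^\gamma)$ by induction.\proofend

\begin{cor}\label{ZoneCor}
A $k$--dimensional set of bounded complexity meets $O(n^{k+\eps})$ pieces of
$\Xi(R)$, where $|R|\le n$.
\end{cor}
\proof
By (R2), its points fill no $(k+1)$--dimensional $N$--grid, if $N$ is a large
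constant.\proofend

\subsection{The ``No--Zigzag Lemma''}

From now on, a \emph{grid\/} $\Pi$ is a $(d-1)$--dimensional $N$--grid with a
point over every box, $N$ being large. By (R2), its map $F$ has generic rank
$d-1$. So, for some coordinate $y$, the Jacobian of $(F,y)$ is not identically
zero. Let $W_\Pi$ be the surface where the numerator of this Jacobian or a
denominator of $F$ vanishes. Off $W_\Pi$, the fibers of $F$ are disjoint unions
of open arcs, since $y$ has no critical point on them.

A \emph{tube\/} over a box $X$ is a component of $F^{-1}(X)\setminus W_\Pi$. The
box is \emph{regular\/} for some given surfaces if every tube over it is
homeomorphic to $X\times\R$, over $X$, so that each of the surfaces corresponds
to $X\times(\text{a finite set})$. The sets $X\times(\text{point})$ which arise
are the \emph{sheets\/} of the surfaces. The sheets in a tube are linearly
ordered, and a connected subset with points on both sides of a sheet meets that
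sheet. By (R1) and (R2), all but $O(N^{d-2})$ boxes are regular for any bounded
number of surfaces of bounded complexity.

A surface $a$ \emph{separates\/} two points \emph{in\/} a set $\Theta$ if they
lie in different components of $\Theta\setminus a$. We want separation in one
tube to imply separation in another. First we need an observation.

\begin{prop}\label{SlopeProp}
For positive $C^1$ functions $f$ of bounded complexity there is a constant
$\Lambda\ge1$ such that $|d\log f/d\log x|>\Lambda$ cannot hold throughout an
interval $[x_0,2^\Lambda x_0]$, $x_0>0$.
\end{prop}
\proof
A non-zero polynomial of bounded degree vanishes at all points $(x,f(x))$. At
each of them, two of its terms agree in absolute value up to a bounded factor.
So $(\log x,\log f(x))$ lies in one of $O(1)$ strips of bounded width, whose
directions come from a fixed finite list. A sufficiently steep graph stays in
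each strip over an interval of bounded length only.\proofend

\begin{lem}[No--Zigzag Lemma]\label{ZigzagLem}
For every large $N$ there is an $m$ such that the following situation is
impossible. We have a grid $\Pi$, a grid $\Pi_X$ for each box $X$ of $\Pi$, and
surfaces $a_1,\dots,a_m$ of complexity $\le b$. For each $i$, for at least half
of the boxes $X$, and for at least half of the boxes $X'$ of each such $\Pi_X$,
there is a connected set $D=D(i,X,X')$ which
\begin{enumerate}[(i)]
\item lies both in a tube $\Theta$ over $X$ and in a tube $\Theta'$ over $X'$;
\item avoids $a_j$ for all $j\ne i$;
\item contains two points which $a_i$ separates in $\Theta'$ but not in
$\Theta$.
\end{enumerate}
\end{lem}
\proof
Let $F$ be the map of $\Pi$. The one-variable functions below have complexity
bounded in terms of $d$ and $b$; let $\Lambda$ serve for them in
Proposition~\ref{SlopeProp}. Put $\delta=1/(d\Lambda)$ and
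$w=\lceil\delta^{-2}\rceil$. Then choose $m'$, $N$ and $m$ large, in this order.
Assume that the situation occurs.

\step1 \emph{Finding zigzags.}
The surface $V_X=W_\Pi\cup F^{-1}(\partial X)$ contains the boundary of $\Theta$
and avoids $\Theta$. For each $i$, discard the $X$ not regular for $a_i$ and the
$X'$ not regular for $a_i,V_X$. We still have ``a third'' in place of ``half''.

The component of $\Theta'\setminus V_X$ which contains $D$ is open and lies in
$\Theta$. Walk in it between the two points of (iii), crossing each intermediate
sheet of $a_i$ exactly once. Each of these sheets meets $D$, and is contained in
a sheet of $a_i$ in $\Theta$. By openness, crossing the former takes us from one
side of the latter to the other. The walk makes at least one crossing, and it
ends in the component of $\Theta\setminus a_i$ where it began. Hence there are
$z,z'\in D\cap a_i$ on \emph{different\/} sheets in $\Theta'$ but on the
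\emph{same\/} sheet in $\Theta$.

\step2 \emph{One more ruler.}
Many of the $a_i$ have the same Boolean formula and the same set of pairs
$(X,X')$. Regard their tuples of defining polynomials as vectors of $\R^{bL}$,
and apply Lemma~\ref{RulerLem} with $C=1$. The point $z$ lies on $a_i$ and on no
other $a_j$. So (b) fails for the evaluation at $z$ of one of the $b$
polynomials. Thus one of $b(bL)^2$ rulers on $\R^d$ maps $z$ into the interval
assigned to $a_i$.

By pigeonholing we can keep $m'$ surfaces, renamed $a_1,\dots,a_{m'}$, for which
this ruler depends only on $(X,X')$. Take the most popular ruler $G$, and
shorten it to intervals $Y_1,\dots,Y_{m'}$. Then, for a proportion $c(d,b)>0$ of
the boxes $X$, and for the same proportion of the boxes $X'$ of each, we have
$G(z)\in Y_i$ for all $i$. Write $\ell(Y)$ for the length of $\log Y$.

\step3 \emph{Slopes of the sheets.}
By (R1), for each $i$ there is a closed set of dimension $\le d-2$ and bounded
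complexity in $\R^{d-1}$ with the following properties. Over each component of
its complement, $a_i\setminus W_\Pi$ is a disjoint union of $C^1$ sections $s$.
Each $f=G\circ s$ lies in $Y_i$ everywhere or nowhere. In the first case, the
absolute value of each $\lambda_k=\partial\log f/\partial\log x_k$ stays in one
of the \emph{ranges\/} $[0,\delta]$, $(\delta,\Lambda]$, $(\Lambda,\infty)$.

By (R2) we can choose $X$ from Step~2 so that the closed block of $(2w+1)^{d-1}$
boxes centered at $X$ avoids these $m'$ sets. Then choose $X'$ from Step~2,
regular for $a_1,\dots,a_{m'},V_X$ together. Let $f_i$ be the function that
belongs to the sheet of $a_i$ in $\Theta$ through $z$ and $z'$. Its values lie
in $Y_i$ on the whole block. Denote the sides of $X$ by $X_k$. By
Proposition~\ref{SlopeProp} and integration,
\begin{equation}\label{SheetEq}
|\lambda_k|\le\Lambda,\qquad\text{and}\qquad
|\lambda_k|\le\delta\ \text{ or }\ \delta\,\ell(X_k)\le\ell(Y_i).
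\end{equation}

\step4 \emph{Slopes of a fiber.}
Let $\gamma$ be the fiber of $\Pi_X$, off $W_{\Pi_X}$, over a point of $X'$. Let
$\gamma_i$ be its closed arc between the two sheets of $a_i$ found in Step~1.
Any sheet that meets $\gamma_i$ also meets $D$. So $\gamma_i$ avoids $V_X$ and
the other $a_j$. Therefore the arcs $\gamma_i$ are pairwise disjoint and lie
over $X$. At both ends of $\gamma_i$ we have
\begin{equation}\label{EndsEq}
G=f_i\circ F\in Y_i.
\end{equation}

Consider the part of $\gamma$ where $F\in X$ and $G$ is defined and positive.
Cut it at $O_{d,b}(1)$ points into open arcs. On each of these, $G$ should be
either constant or a $C^1$ parameter; in the second case the absolute value of
each $\kappa_k=d\log F_k/d\log G$ should stay in one of the three ranges. Call
the limits of $G$ at the ends of these arcs \emph{critical}.

For all but $O(w)$ indices $i$, the arc $\gamma_i$ lies in one of the open arcs,
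and the closure of $Y_{i-w}\cup\dots\cup Y_{i+w}$ contains no critical value. As
$m'$ is large, there are $w+1$ consecutive such indices. Pick the one with the
least $\ell(Y_i)$. Along the open arc that contains $\gamma_i$, the parameter
$G$ runs through all of $Y_{i-w},\dots,Y_{i+w}$. Hence
\begin{equation}\label{FiberEq}
|\kappa_k|\le\Lambda,\qquad\text{and}\qquad
|\kappa_k|\le\delta\ \text{ or }\ \delta(w+1)\,\ell(Y_i)\le\ell(X_k).
\end{equation}
Since $\delta^2(w+1)>1$, the last alternatives of (\ref{SheetEq}) and
(\ref{FiberEq}) exclude each other. So along $\gamma_i$ we have
$$\Bigl|\frac{d\log(f_i\circ F)}{d\log G}\Bigr|
\le\sum_{k=1}^{d-1}|\lambda_k\kappa_k|\le(d-1)\delta\Lambda<1.$$
This contradicts (\ref{EndsEq}).\proofend

\subsection{Trees and sites}

Fix $\alpha$ and $A$. In every pair $(H,P)$ below, $P$ is $\alpha$--sparse up to
the factor $A$; this property passes to subfamilies of $H$. We write $H[X]$ for
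the set of surfaces which meet $X$. Closeness and $\Xi$ for a family of surfaces
refer to their defining polynomials.

Subfamilies $R_1,\dots,R_T\subset H$ define a \emph{tree\/} of depth $T$. Its
root is $\R^d$. The children of a node $\sigma$ of level $t-1$ are those
components of the sets $\sigma\cap\xi$, $\xi\in\Xi(R_t[\sigma])$, which meet
$P$. The nodes of level $t$ are disjoint, cover $P$, and have complexity
$O_T(1)$. They avoid the surfaces of $R_t$, for a node which met one would be
contained in it.

We speak of an \emph{$r$--tree\/} if always $|R_t|\le r^t$ and
$|R_t[\sigma]|\le r$. By Corollary~\ref{ZoneCor}, a node then has
$O(r^{d+\eps})$ children, of which $O(r^{d-1+\eps})$ meet a given surface of
complexity $O_T(1)$. Maximizing over all $(H,P)$ and all $r$--trees of depth
$T$, put
$$g(T)=\limsup_{r\to\infty}\ \max\log_r(\#\text{ of leaves}),\qquad
\beta=\limsup_{T\to\infty}\frac{g(T)}T\le d.$$

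\emph{Random trees\/} are obtained as follows. Let $E\subset H$, $|H|\le n$,
$|E|\le n'\le n$ and $r_0^T\le n'$. Give the surfaces independent uniform labels
from $[0,1]$. Let $R_t$ consist of those with label $\le r_0^t/n$, and of the
members of $E$ with label $\le r_0^t/n'$; put $R_0=\emptyset$. By (R2) and
Chernoff's bound, with high probability $|R_t|=O(r_0^t\log n)$, and every range
$Q$ of complexity $O_T(1)$ which is disjoint from $R_t$ satisfies
\begin{equation}\label{NetEq}
|Q|=O\Bigl(\frac{n\log n}{r_0^t}\Bigr),\quad
|Q\cap E|=O\Bigl(\frac{n'\log n}{r_0^t}\Bigr),\quad
|Q\cap R_{t+1}|=O(r_0\log n).
\end{equation}
In particular, we get an $r$--tree with $r=O_T(r_0\log n)$.

Our aim is $\beta\le\alpha$. \emph{Assume from now on that $\beta>\alpha$.} We
shall work with sequences of configurations in which $n\to\infty$, and
$x\lesssim y$ will mean $x\le n^{o(1)}y$.

\begin{defn}
A \emph{system of order $B$\/} is a sequence of pairs $(H,P)$ with $|H|\le n$,
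integers $J\to\infty$, and finite families $\Sigma$ of \emph{sites}. A site
consists of a point $p\in P$, surfaces $a_1,\dots,a_B\in H$, and connected
\emph{shells\/} $\tau_1\subset\dots\subset\tau_J$ which contain $p$. We require
that
\begin{enumerate}[(S1)]
\item each $a_i$ meets $\tau_1$, and any $B$--tuple belongs to $\lesssim1$
sites;
\item any point lies in $\tau_J$ for $\lesssim1$ sites;
\item for $j<J$, a connected set which meets $\tau_j$ and is $C_0$--small for
$H[\tau_{j+1}]$ is contained in $\tau_{j+1}$.
\end{enumerate}
Let $\beta_B$ be the supremum of $\limsup\log_n|\Sigma|$ over all such systems.
\end{defn}
We have $\beta_B\le B$, and a diagonal argument shows that the supremum is
attained. Outer shells may be dropped, as long as $J\to\infty$. A site
\emph{lies in\/} a set if all its shells do.

\begin{lem}\label{SitesLem}
There is a $B$ with $\beta_B\ge\beta$.
\end{lem}
\proof
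Let $C_1\ge C_0$ be the constant $C'$ of Lemma~\ref{CompressLem} for $C=C_0$.
Call a child of a node $\sigma$ of level $t-1$ \emph{inner\/} if none of its
points is $C_1$--close, for $R_t[\sigma]$, to a point of the boundary
$\partial\sigma$. This boundary meets $O(r^{d-1+\eps})$ pieces, and the points
$C_1$--close to points of one piece form an $O(1)$--small set. So only
$O(r^{d-1+\eps})$ children are not inner.

Let $T\to\infty$ so that $g(T)/T\to\beta$. There is an $e=o(T)$, $e\ge1$, with
$g(T)\ge\beta T-e$ and $g(t)\le\beta t+e$ for all $t\le T$. Choose $v=o(T)$ and
$J\to\infty$ with $e+J=o(v)$. For each $T$ take a very large $r$ and an
$r$--tree with $\ge r^{\beta T-e-1}$ leaves. Put $H=\bigcup R_t$ and $n=Tr^T$.
The number of leaves whose branch has at most $J$ inner nodes on the last $v$
levels is at most
$$r^{\beta(T-v)+e+(d-1)v+J+1}=o(r^{\beta T-e-1}).$$

For each of the other leaves pick a point $p\in P$ in it, and inner nodes
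$\tau_0\subset\tau_1\subset\dots\subset\tau_J$ of its branch, on distinct levels
$>T-v$. A node of level $T-v$ contains $\lesssim1$ leaves, whence (S2). A set as
in (S3) avoids the boundary of the parent of $\tau_j$. So it stays in that
parent, which is contained in $\tau_{j+1}$.

Let $\sigma$ be the parent of $\tau_0$. Apply Lemma~\ref{CompressLem} to $p$ and
to the polynomials used for subdividing $\sigma$. Let $a_1,\dots,a_B$ be the
surfaces to which the members of $R'$ belong, repeated if necessary so that
$B=C_1$. They meet $\sigma\subset\tau_1$. The piece of
$\Xi(\{a_1,\dots,a_B\})$ through $p$ avoids $\partial\sigma$, so it lies in
$\sigma$. (In particular $R'\ne\emptyset$, since $\sigma$ does not contain all
leaves.) Thus a tuple allows only $O(1)$ nodes of level $T-v$, and (S1)
follows.\proofend

\begin{lem}[Cutting Lemma]\label{CutLem}
Let $\Sigma$ be a system and $E\subset H$ with $|E|\le n'\le n$. Let $M$ be
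fixed, $\rho\ge n^{\Omega(1)}$ and $\rho^M\le n'$. After dropping some outer
shells, we can find a tree of connected sets with levels $0,\dots,M$, and
families $S_1\subset\dots\subset S_M\subset H$, as follows.
\begin{enumerate}[(i)]
\item Level $t$ consists of $\lesssim\rho^{\beta t}$ disjoint nodes. Each is met
by $\lesssim n\rho^{-t}$ members of $H$ and by $\lesssim n'\rho^{-t}$ members of
$E$.
\item All but $\lesssim\rho^{\beta t}(n\rho^{-t})^{d-1}$ sites lie in nodes of
level $t$.
\item A node has $\lesssim\rho^{dj}$ descendants $j$ levels below it. Of these,
$\lesssim\rho^{(d-1)j}$ meet any given surface of bounded complexity.
\item For fixed $N$ and $\eta>0$, any $\rho^{d-2+\eta}$ children of a node fill
a grid.
\item Given a node $\sigma$ of level $\le t$, call the components of
$\sigma\setminus\bigcup S_t$ which meet $P$ its \emph{$t$--chambers}. There are
$\lesssim\rho^{\alpha t}$ of them, and each descendant of level $t$ lies in one.
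Two points of $P$ in a $t$--chamber are separated in $\sigma$ by
$\lesssim n\rho^{-t}$ surfaces.
\end{enumerate}
\end{lem}
\proof
Take a random tree of depth $MT$ with $r_0=\rho^{1/T}$, keep every $T$--th
level, and put $S_t=R_{tT}$. Here $T\to\infty$ so slowly that $T=o(J)$, and that
all constants and errors which depend on $T$ contribute $n^{o(1)}$. Then (i) and
(iii) follow from the definition of $\beta$, from (\ref{NetEq}) and from
Corollary~\ref{ZoneCor}.

For (ii), drop one shell at each of the $MT$ original levels. Suppose that
$\tau_{j+1}$ lies in a node $\sigma$ of original level $l$, but $\tau_j$ lies in
no child. Then $\tau_j$ meets the boundary of a child. There are $\lesssim1$
children, so their boundaries meet $\lesssim(nr_0^{-l})^{d-1}$ pieces of
$\Xi(H[\sigma])$. By (S3), one of these pieces is contained in $\tau_{j+1}$. By
(S2), each piece serves $\lesssim1$ sites. Thus we lose
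$\lesssim r_0^{\beta l}(nr_0^{-l})^{d-1}$ sites at level $l$, and this bound
increases with $l$.

For (iv), note that some intermediate node has $\ge r_0^{d-2+\eta}$ original
children which contain one of the given sets. A piece gives rise to $O_T(1)$
children, so Lemma~\ref{GridLem} applies to the respective pieces, with $k=d-1$.

In (v), the last assertion follows from (\ref{NetEq}), since no member of $S_t$
separates the two points. We are left to count the chambers. At most
$A|S_t|^\alpha$ of them are whole cells of $S_t$. Any other has a point of
$\partial\sigma\setminus\bigcup S_t$ in its closure. Triangulate $\R^d$
compatibly with $\sigma$. Let $\Delta\subset\partial\sigma$ and
$\Delta'\subset\sigma$ be open simplices with $\Delta\subset\overline{\Delta'}$.
Near a component of $\Delta\setminus\bigcup S_t$, all points of $\Delta'$ belong
to a single component of $\sigma\setminus\bigcup S_t$. By (R2), there are
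therefore $O_T(|S_t|^{d-1})$ such chambers.\proofend

\subsection{Proof of the Main Theorem~\ref{MainThm}}

We still assume $\beta>\alpha$. Let $B\ge1$ be the least order with
$\beta_B\ge\beta$, and let $\Sigma$ be a system of this order with
$|\Sigma|=n^{\beta_B+o(1)}$. Put $\eta=(\beta-d+1)/3$, so that $0<\eta\le1/3$.

Take $N$ and $m$ from Lemma~\ref{ZigzagLem}, with $N$ so large that more than
half of the boxes of a grid are regular for any three members of $H$. Choose
integers $u,u',K$ with
$$\eta u\ge dN^{2d},\qquad u'=duN^d,\qquad 4dB/K<(\beta-\alpha)/2,$$
and then a large $M$. Put $\rho=n^{1/M}$. Apply Lemma~\ref{CutLem} with
$E=\emptyset$, $n'=n$ and levels $0,\dots,M-1$.

\step1 \emph{Negligible families.}
The sites that lie in a node $\sigma$ form a system for $H[\sigma]$. So (i) and
(ii) give $n^{\beta_B}\lesssim\rho^\beta(n/\rho)^{\beta_B}$, whence
$\beta_B=\beta$. Consequently,
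\begin{equation}\label{NodeEq}
\text{a node of level $k$ contains }\lesssim\rho^{\beta(M-k)}\text{ sites.}
\end{equation}
Call a family of sites \emph{negligible\/} if its size is $\lesssim n^{\beta-c}$
for a constant $c>0$. By (ii), the sites which lie in no node of level $M-1$ are
negligible; we delete them. For any $i\le B$ we have the following two rules.
\begin{enumerate}[(N1)]
\item \emph{Let $k\le M-1$. Give each node $\sigma$ of level $k$ a set
$E_\sigma$ of $\lesssim\rho^{M-k-\eta}$ surfaces. Then the sites whose $a_i$
belongs to the set of their node are negligible.}

Indeed, apply Lemma~\ref{CutLem} anew to the system in $\sigma$, with
$E=E_\sigma\cap H[\sigma]$, one level, and ratio $\rho_1=\rho^{M-k-\eta}$. Each
new node is met by $\lesssim\rho^\eta$ surfaces of $H[\sigma]$, and by
$\lesssim1$ from $E_\sigma$. For a fixed value of $a_i$, its sites form a system
of order $B-1$. So $\sigma$ contributes
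$\lesssim\rho_1^\beta\rho^{\eta\max(\beta_{B-1},d-1)}$ sites, including those
which lie in no new node. The maximum in the exponent is less than $\beta$.

\item \emph{Let $k\le M-2$. For each node $\sigma$ of level $k$ and each
$a\in H[\sigma]$, list fewer than $\rho^{d-2+\eta}$ children of $\sigma$. Then
the sites whose node of level $k+1$ is listed for their $a_i$ are negligible.}

Indeed, the lists have $\lesssim\rho^{\beta k+M-k+d-2+\eta}$ entries in all. So
$\lesssim\rho^{\beta(k+1)-\eta}$ nodes are listed for $\rho^{M-k-1-\eta}$ or
more surfaces. Use (\ref{NodeEq}) for these nodes and (N1) for the others.
\end{enumerate}

For each node $\sigma$ and each tuple of $N^{d-1}$ children which fills a grid,
fix one such grid, and write $\sigma_X$ for the child in the tuple that lies
over the box $X$. These are \emph{the grids of $\sigma$}; there are
$\lesssim\rho^{dN^{d-1}}$ of them.

Delete a site if, for some $k\le M-1-u$, its node of level $k+u$ meets $W_\Pi$,
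where $\Pi$ is a grid of its node of level $k$. By (iii), this concerns
$\lesssim\rho^{\beta k+dN^{d-1}+(d-1)u}\le\rho^{\beta(k+u)-\eta u}$ nodes. By
(\ref{NodeEq}), the deleted sites are negligible.

\step2 \emph{Counting small tuples.}
All chambers will be taken in nodes of level $u$. Consider the levels $M-1-ju'$
for $0\le j\le K$. There are fewer than $n^{2d}$ sites. So each site has two
consecutive ones of these levels, $t$ and $t+u'$, such that its
$(t+u')$--chamber contains at least $n^{-2d/K}$ times as many sites as its
$t$--chamber. Fix the most popular $t$ and keep only the sites that chose it.

Now each $t$--chamber $\omega$ has at most $n^{2d/K}$ $(t+u')$--chambers which
still contain sites. Pick a point of $P$ in each of these, its \emph{center}.
Let $H_\omega$ be the set of surfaces which separate two centers of $\omega$ in
their node of level $u$. By (v),
$$|H_\omega|\lesssim n^{4d/K}\rho^{M-t}\le n^{4d/K}\rho^{Ku'+1}.$$
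By (i), (v) and (S1), the number of sites whose surfaces $a_1,\dots,a_B$ all
belong to the set $H_\omega$ of their own $t$--chamber is
$$\lesssim\rho^{du}\cdot n^\alpha\cdot\bigl(n^{4d/K}\rho^{Ku'+1}\bigr)^B.$$
This is negligible if $M$ is large. Hence there are an index $i$ and a family
$\Sigma'$ of $n^{\beta-o(1)}$ sites such that
\begin{equation}\label{NoSepEq}
a_i\notin H_\omega\quad\text{for each site of $\Sigma'$ and its
$t$--chamber }\omega.
\end{equation}
From now on, \emph{the surface\/} of a site is its $a_i$. A node is
\emph{active\/} if it contains a site of $\Sigma'$.

Let $\sigma$ be a node of level $k\le t-u$, let $\Pi$ be one of its grids, and
let $a\in H$. A box $X$ of $\Pi$ is \emph{good for $a$\/} if some active node of
level $t$ inside $\sigma_X$ contains two points $p,q\in P$ such that
\begin{center}
$a$ separates $p,q$ in a tube over $X$, but not in their node of level $u$.
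\end{center}
By the last deletion of Step~1, every active node of level $k+u$ inside
$\sigma_X$ lies in a single tube over $X$. For $k=0$ this shows that no box is
good, because separation in a tube implies separation in any subset of it which
contains the two points.

Call $(a,\sigma)$ a \emph{good pair\/} if at least half of the boxes of some
grid of $\sigma$ are good for $a$. We shall reach a contradiction by proving the
following, for $k=t-u,\dots,1,0$.
\begin{itemize}
\item[$(*_k)$] For all but a negligible part of $\Sigma'$, the surface of the
site and its node of level $k$ form a good pair.
\end{itemize}

\step3 \emph{The case $k=t-u$.}
For a pair $(a,\sigma)$, list the children which contain a site of $\Sigma'$
with surface $a$. By (N2) we may ignore the pairs with fewer than
$\rho^{d-2+\eta}$ children listed. For each of the others, (iv) provides a grid
of $\sigma$, and a site of $\Sigma'$ with surface $a$ in every $\sigma_X$.
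Classify the surfaces $a$ by this grid and by the nodes of level $t$ of these
sites. For a given $\sigma$ there are $\lesssim\rho^{u'}$ classes.

Draw an arrow from $a$ to $a'\ne a$ if, for one of the sites chosen for $a$,
either $a'$ meets its node of level $t+u'$, or $a'$ separates its point from the
center of its $(t+u')$--chamber, in the node of level $u$. By (i) and (v), the
out-degrees are $\lesssim\rho^{M-t-u'}$.

Suppose that three independent surfaces of one class form non-good pairs with
$\sigma$ and have the same good boxes. Choose a box $X$ which is regular for the
three and good for none. The three sites chosen in $\sigma_X$ lie in one active
node of level $t$, hence in one tube. Each of their nodes of level $t+u'$ meets
a sheet of its own surface and avoids the other two surfaces. So these three
sheets are distinct.

Let $a$ be the surface of the middle sheet, and let $p,q$ be the points of the
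other two sites. Then $a$ separates $p,q$ in the tube. In the node of level $u$,
however, $a$ separates neither of them from its center, and by (\ref{NoSepEq})
it does not separate the two centers. Thus $X$ is good for $a$, a contradiction.

By (R3), only $\lesssim\rho^{M-t}\le\rho^{M-k-1}$ of the surfaces considered
form non-good pairs with $\sigma$. Now (N1) gives $(*_{t-u})$.

\step4 \emph{From $k+1$ to $k$.}
This time, list for $(a,\sigma)$ the children $\sigma'$ for which $(a,\sigma')$
is good. By $(*_{k+1})$ and (N2), we may again ignore the pairs with fewer than
$\rho^{d-2+\eta}$ children listed. Each of the others gives a grid $\Pi$ of
$\sigma$ and, for every box $X$, a grid $\Pi_X$ of $\sigma_X$, at least half of
whose boxes $X'$ are good for $a$. Classify the surfaces by all these grids.
There are $\lesssim\rho^{2dN^{2d}}\le\rho^u$ classes.

For a good $X'$, fix its points $p,q$, and let $D$ be their node of level
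$k+1+u$. It is active, so it lies both in a tube over $X'$ and in a tube over
$X$. The surface $a$ separates $p,q$ in the former. If $X$ is not good for $a$,
then it does not separate them in the latter.

Draw arrows from $a$ to the other surfaces which meet one of its sets $D$. The
out-degrees are $\lesssim\rho^{M-k-1-u}$. By the No--Zigzag Lemma, a class
cannot contain $m$ independent surfaces which form non-good pairs with $\sigma$.
So, by (R3), there are $\lesssim\rho^{M-k-1}$ such surfaces in all classes
together, and (N1) gives $(*_k)$.

\step5 \emph{Conclusion.}
There are no good pairs on level $0$, while $\Sigma'$ is not negligible. So
$(*_0)$ is absurd, and we have proved $\beta\le\alpha$.

Now let $(H,P)$ and $\eps$ be as in the Theorem. Fix a large $T$ with
$g(T)\le(\alpha+\eps/2)T$. Take a random tree with $E=\emptyset$, $n'=n$ and
$r_0=n^{1/T}$. It has $O(n^{\alpha+\eps})$ leaves, each of complexity $O_T(1)$.
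They are disjoint and cover $P$, and they avoid all surfaces since $R_T=H$. Cut
each leaf into $O_T(1)$ cylindrical cells, and keep those which meet
$P$.\proofend

\begin{rem}
The last tree has bounded depth, and each node has $n^{O(1/T)}$ children. Attach
the point location structure of \cite{CEGS} to every node, with $T$ large. Then
membership in a single cell, or in the free space of Corollary~\ref{UnionCor},
can be decided in $O(\log n)$ time. The storage obeys the same bound as the size
of the decomposition.
\end{rem}

\end{document}
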